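\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\can}{\mathrm{can}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Infinitely many disjoint exact Lagrangian tori\\ in a Weinstein domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 4$, we construct a Weinstein domain of dimension $2n$ that contains infinitely many pairwise disjoint exact Lagrangian tori. In these dimensions, this settles the torus case of Seidel's problem of bounding collections of disjoint Lagrangians in a Liouville manifold. We also obtain simply connected examples for every $n\geq 5$. The domains are glued from finitely many local models along a triangulated surface, and the Lagrangians arise by rescaling the triangles.
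\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\lambda)$ be a Liouville domain of dimension $2n$. A closed Lagrangian submanifold $L\subset X$ is called exact if $\lambda|_L$ is exact. By Gromov's theorem, no Hamiltonian isotopy displaces such an $L$ from itself, and so exact Lagrangians have no disjoint exact parallel copies. One may therefore ask whether the number of pairwise disjoint closed exact Lagrangians in $X$ is bounded. For $n=1$ it is, by the topology of surfaces. In higher dimensions, the problem of bounding collections of disjoint Lagrangians was put forward by Seidel \cite{Sei14}, as a way of measuring the size of a symplectic manifold.

There are bounds of several kinds. Disjoint oriented Lagrangians with non-zero Euler characteristic are linearly independent in homology \cite[Thm.~1.1]{Sei14}. The same holds for the components of a regular Lagrangian in the sense of \cite{EGL20}, because the ambient domain arises from their cotangent bundles by attaching handles of index at most $n$. If $n>1$ is odd, $c_1(X)=0$ and $X$ admits a dilation \cite{SS12}, then Seidel bounds the number of disjoint Spin homology spheres \cite[Thm.~1.4]{Sei14}. For related results, see \cite{Li19} and, in the closed monotone case, \cite{EP09}. In the other direction, Keating--Smith--Wemyss \cite[Prop.~6.11]{KSW26} find infinitely many disjoint Lagrangian spheres in a compact symplectic six-manifold. They separate the spheres by irrational fluxes, which are not available in the exact setting. For the cardinalities of general Lagrangian packings, see \cite{BCC26}.\\

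This paper concerns tori, which are seen neither by the intersection form nor by Seidel's theorem. We show that there is no bound for them, even in a Weinstein domain. The proof has three parts:
\begin{itemize}
\item We introduce overlap systems, which are sequences of closed manifolds built from finitely many local pieces. We show that all members of such a sequence immerse into one Weinstein domain.
\item We prove that if any two sheets of these immersions can be separated from each other, then all sheets can be separated at once after taking the product with a circle.
\item We construct overlap systems with this property from triangulated surfaces.
\end{itemize}
We state the results in Section~\ref{introsec:results} and outline the construction in Section~\ref{introsec:method}.

\subsection{Disjoint exact Lagrangians}\label{introsec:results}

\begin{introthm}[Corollary~\ref{cor:tori}]\label{introthm:tori}
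For every $n\geq 4$, there is a Weinstein domain of dimension $2n$ with $c_1=0$ that contains infinitely many pairwise disjoint embedded exact Lagrangian tori, all of Maslov class zero.
\end{introthm}

The tori lie in one compact domain simultaneously. Theorem~\ref{introthm:tori} follows from the case $Y=T^3$, $m=1$ of the next result.

\begin{introthm}[Theorem~\ref{thm:main}]\label{introthm:main}
Let $Y$ be the total space of an oriented circle bundle over $S^2$ or $T^2$. There is a six-dimensional Weinstein domain $X$ such that, for every $m\geq 1$, the product $X\times D^*S^m$ contains infinitely many pairwise disjoint embedded exact Lagrangians diffeomorphic to $Y\times S^m$.
\end{introthm}

For $Y=S^3$ we obtain simply connected examples in every dimension $2n\geq 10$. These also show that the topological hypotheses in Seidel's theorems cannot be replaced by simple connectivity, see Remark~\ref{rem:dilation}. We do not settle the problem for Lagrangian spheres, nor in dimensions $4$ and $6$.

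\subsection{Gluing and separating sheets}\label{introsec:method}

Enlarge the triangles of a triangulated surface to size $N$. Identify two points if they differ by an integral translation that preserves their distances to the nearby edges. For large $N$, the quotient does not depend on $N$. It is a variant of the complex that Anderson--Putnam \cite{AP98} associate with a tiling. Circle bundles over the enlarged surfaces then immerse into a single Weinstein domain, with about $N^2$ sheets.

Two sheets run parallel to each other over a shrunken copy of the star of a cell. Whether they can be separated depends only on how they diverge along the boundary of this star. We introduce a local modification, called an exit, and show that the sheets can be separated if the boundary meets exactly one exit. To distribute the exits correctly is to choose a combinatorial vector field in the sense of Forman \cite{For98}.

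The perturbations that separate different pairs of sheets need not be compatible. We make them independent using the additional sphere. Each sheet is labelled by a point in the plane, which defines a linear function on the sphere. Two sheets then meet only over two antipodal points of the sphere, and these points depend on the pair. The labels move by rigid rotations, so that the linear functions do not interfere with the perturbations. An auxiliary sphere is also used to separate sheets, by a different mechanism, in the counterexample to the nearby Lagrangian conjecture in \cite{OAI26}.

\subsection{Notation}

We follow \cite{CE12}. A Weinstein domain is a Liouville domain whose Liouville field $Z$ satisfies $Z\psi\geq c\,(|Z|^2+|d\psi|^2)$ for some $c>0$ and some Morse function $\psi$ that has the boundary as its regular maximal level. We write $\lambda_\can$ for the canonical form on a cotangent bundle, and $D^*$ for the unit codisc bundle. We call a function \emph{regular} if it has no critical points, and put $s_+=\max(s,0)$. We regard $S^m$ as the unit sphere in $\C\times\R^{m-1}$.

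\section{Overlap systems}

This section sets up a framework for immersing infinitely many manifolds into one Weinstein domain. We give the definitions in Section~\ref{subsec:def} and construct the domain in Section~\ref{subsec:thick}.

\subsection{Overlaps}\label{subsec:def}

Let $M_0,M_1,\dots$ be closed Riemannian manifolds of the same dimension, and let $\sim$ be an equivalence relation on $M=\coprod_n M_n$. Suppose that the set of pairs $p\neq q$ with $p\sim q$ is the disjoint union of the graphs of isometric open embeddings
\[ t\colon R_t\longrightarrow M_{n'}\,,\qquad R_t\subset M_n\text{ open}\,,\]
called \emph{overlaps}. We assume that there are finitely many overlaps for each pair $(n,n')$, that the inverse of an overlap is an overlap, and that each $t$ extends to an open embedding of a neighbourhood of the closure $\overline{R}_t$. A function on $M$ is \emph{invariant} if it is constant on equivalence classes.

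\begin{definition}\label{def:system}
An \emph{overlap system} consists of these data and two smooth functions $h,f\colon M\to\R$ with the following properties. Here $\xi=\nabla h$ and $F_t=f-f\circ t$.
\begin{enumerate}[(O1)]
\item The function $h$ is invariant, and $\|\nabla\xi\|<\frac12$.
\item For every $p\in M\setminus M_0$ there is an overlap $t$ with $t(p)\in M_0$ and $F_t=0$ near $p$.
\item For every overlap $t$, the backward flow of $\xi$ preserves $R_t$. Moreover $\xi F_t=F_t$ on $R_t$, and $dF_t\neq0$ at every point of $\partial R_t$.
\item The differentials of invariant smooth functions span each cotangent space of $M_0$.
\end{enumerate}
\end{definition}

The functions $F_t$ will typically vanish on large open sets. The next notion says that their critical points can be removed, one overlap at a time.

\begin{definition}
Consider an overlap system.
\begin{enumerate}[(1)]
\item It is \emph{removable} if, for every overlap $t$, there is a compactly supported smooth function $g_t$ on $R_t$ such that $F_t+g_t$ is regular on $R_t$.
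\item A \emph{phase} is a smooth function $\varphi\colon M\to\R$ such that, for every overlap $t$, the difference $\varphi\circ t-\varphi$ is a constant that does not lie in $\pi\Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:small}
In a removable overlap system, each $g_t$ can be chosen arbitrarily $C^1$-small.
\end{lemma}

\begin{proof}
Let $\phi_T$ be the flow of $\xi$, and put $g^T=e^{-T}g_t\circ\phi_T$ for $T>0$. This function has compact support in $\phi_{-T}(R_t)\subset R_t$. By (O1), its $C^1$-norm is $O(e^{-T/2})$.

On $\phi_{-T}(R_t)$ we have $F_t+g^T=e^{-T}(F_t+g_t)\circ\phi_T$, which is regular. Near any other point $p\in R_t$, the function $g^T$ vanishes. The forward orbit of such a $p$ reaches $\partial R_t$, so that $dF_t(p)\neq0$ by (O3).
\end{proof}

\subsection{The Weinstein thickening}\label{subsec:thick}

Fix an overlap system. The quotient $E=M/{\sim}$ is a Riemannian manifold, except that it need not be Hausdorff. The projection $M\to E$ is a local isometry, and its restriction to $M_0$ is surjective. It induces a local symplectomorphism $\Pi\colon T^*M\to T^*E$.

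\begin{proposition}\label{prop:thick}
There are a number $\epsilon>0$ and a Weinstein domain $(X,\lambda)$, embedded in $T^*E$ with codimension zero, such that:
\begin{enumerate}[(1)]
\item The form $\lambda-\lambda_\can$ is exact.
\item If $\alpha\in T_p^*M$ satisfies $|\alpha-df(p)|\leq\epsilon$, then $\Pi(\alpha)$ lies in the interior of $X$.
\end{enumerate}
\end{proposition}

The Liouville form below is modelled on the standard Weinstein structure of a cotangent bundle \cite[Ch.~11]{CE12}.

\begin{proof}
For $r\geq0$, put
\[ \Lambda_r=\Pi\big(\{\alpha\in T^*M_0:|\alpha-df|\leq r\}\big)\,.\]
By (O2), replacing $M_0$ with $M$ gives the same set. Since $\Pi$ is open, $\Lambda_{r'}$ is a neighbourhood of $\Lambda_r$ whenever $r'>r$.

\medskip\noindent\emph{Step 1: $\Lambda_0$ has a Hausdorff neighbourhood.}
Let $p\neq q$ be points of $M_0$, and suppose that $\Pi(df(p))$ and $\Pi(df(q))$ have no disjoint neighbourhoods. There are only finitely many overlaps from $M_0$ to itself. Hence one of them satisfies $p\in\overline R_t$, $t(p)=q$ and $dF_t(p)=0$. By (O3) we have $p\in R_t$, so the two points of $T^*E$ coincide.

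Now consider the set of pairs of distinct points of $T^*E$ that have no disjoint neighbourhoods. It is closed in $T^*E\times T^*E$, because $T^*E$ is locally Hausdorff. We have shown that it misses $\Lambda_0\times\Lambda_0$. As $\Lambda_0$ is quasi-compact, it misses $U\times U$ for some open set $U\supset\Lambda_0$. This $U$ is Hausdorff. We choose $\epsilon$ with $\Lambda_{4\epsilon}\subset U$, and work in $U$ from now on.

\medskip\noindent\emph{Step 2: a Liouville domain.}
The function $H=f-\xi f$ is invariant by (O3). Thus $H$ and $\xi$ descend to $E$, and we can define
\[ \lambda_\xi=\lambda_\can-d\big(\alpha(\xi)+H\big)\,,\]
where $\alpha$ denotes the point of $T^*E$. With respect to the Levi-Civita connection, the Liouville field $Z_\xi$ of $\lambda_\xi$ has horizontal part $\xi$ and vertical part
\begin{equation}\label{eq:vertical}
V_\xi(\alpha)=\alpha-\alpha\circ\nabla\xi-dH\,.
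\end{equation}
The pullback of $\lambda_\xi$ to $T^*M_0$ vanishes on the graph of $df$, so its Liouville flow preserves this graph. By \eqref{eq:vertical} and (O1), the distance between two covectors in one fibre grows at a rate of at least $\frac12$. Therefore the flow satisfies $Z_\xi^{-T}(\Lambda_r)\subset\Lambda_{e^{-T/2}r}$ for $T\geq 0$ and $r\leq4\epsilon$.

Choose a smooth function $\varrho\geq0$ that vanishes on $\Lambda_\epsilon$ and equals $1$ outside $\Lambda_{2\epsilon}$. Near $\Lambda_{3\epsilon}$, put
\[ \rho=\int_0^\infty e^T\,\varrho\circ Z_\xi^{-T}\,dT\,.\]
The integrand vanishes for large $T$, so $\rho$ is smooth, and $Z_\xi\rho=\rho+\varrho$. The function $\rho$ vanishes on $\Lambda_\epsilon$ and is positive on the boundary of the compact set $\Lambda_{3\epsilon}$. For small $c>0$, the set $X=\Lambda_{3\epsilon}\cap\{\rho\leq c\}$ is therefore a compact manifold along whose boundary $Z_\xi$ points outwards. It satisfies (2).

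\medskip\noindent\emph{Step 3: a Weinstein structure.}
By (O4) and Sard's theorem, there is an invariant function $h'$, arbitrarily $C^2$-close to $h$, that is Morse on $M_0$ and hence on $E$. Put $\xi'=\nabla h'$ and $\lambda=\lambda_{\xi'}$, keeping the same $H$. We may assume that $\|\nabla\xi'\|<\frac12$ and that $Z=Z_{\xi'}$ still points out of $X$. Write $V=V_{\xi'}$. By \eqref{eq:vertical}, there is a constant $C$ such that
\[ Z|V|^2\geq|V|^2-C\,|\xi'|\,|V|\qquad\text{on }X\,.\]
For large $K$, the function $\psi=Kh'+|V|^2$ thus satisfies
\[ Z\psi\geq\tfrac12\big(|\xi'|^2+|V|^2\big)=\tfrac12|Z|^2\,,\qquad |d\psi|=O(|Z|)\,.\]
The map $V$ is an affine isomorphism on each fibre, so it can be used as a fibre coordinate. In this coordinate one sees that $\psi$ is Morse.

It remains to make $\partial X$ a level set. Let $\zeta$ be a function of the flow time in a collar of $\partial X$ that increases from $0$ to $1$, and has positive derivative wherever it is positive. We replace $\psi$ with $(1-\zeta)\psi+\zeta K'$, where $K'>\max\psi$. On the collar, the derivative of this function along $Z$ is positive.
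\end{proof}

\section{Separating all sheets at once}

We now pass from removing the intersections of two sheets to removing all intersections. This is the only place where the additional sphere is used.

\begin{theorem}\label{thm:separation}
Consider a removable overlap system that admits a phase, and let $X$ be as in Proposition~\ref{prop:thick}. For every $m\geq1$, there are exact Lagrangian embeddings
\[ M_n\times S^m\hookrightarrow X\times D^*S^m\,,\qquad n\geq0\,,\]
with pairwise disjoint images. They are transverse to the cotangent fibres.
\end{theorem}

\begin{proof}
Let $\varphi$ be a phase. We will choose numbers $r_n>0$ and a smooth function $k$ on $M\times S^m$. Given these, we label a point $p\in M_n$ by $z(p)=r_ne^{i\varphi(p)}\in\C\subset\R^{m+1}$, and we put
\[ \tilde f(p,v)=f(p)+\langle z(p),v\rangle+k(p,v)\,.\]
We will arrange the following.
\begin{enumerate}[(a)]
\item We have $|d(\tilde f-f)|<\min(\epsilon,1)$.
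\item For every overlap $t$, the function $\tilde f(q,v)-\tilde f(t(q),v)$ is regular on $R_t\times S^m$.
\item The function $k$ vanishes near the set $\{v=\pm e^{i\varphi(p)}\}$. For every $p$, the only critical points of $v\mapsto\langle z(p),v\rangle+k(p,v)$ are $\pm e^{i\varphi(p)}$.
\end{enumerate}
By (a), the graph of $d\tilde f$ defines an exact Lagrangian immersion $M\times S^m\to X\times D^*S^m$, transverse to the fibres. By (b), this immersion is injective, which proves the theorem. Condition (c) serves the induction.

Suppose that the choices have been made on $M_0,\dots,M_{n-1}$. For distinct equivalent points $p,q$, we define the \emph{poles} of $(p,q)$ to be the two points $\pm(z(q)-z(p))/|z(q)-z(p)|$ of $S^m$. They are the critical points of $v\mapsto\langle z(q)-z(p),v\rangle$.

\medskip\noindent\emph{Choice of $r_n$.}
Consider the labels of the points of one equivalence class in $M_0\sqcup\dots\sqcup M_n$. Phase differences are constant on overlaps. Hence these labels form one of finitely many configurations, up to rotation. No line through two labels contains the origin, because phase differences do not lie in $\pi\Z$.

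If $r_n$ is small enough, then no three labels are collinear. Indeed, three earlier labels are not collinear by induction, and three labels from $M_n$ lie on a circle. A line through two earlier labels stays away from the origin. A line through two labels from $M_n$ contains a given earlier label for at most one value of $r_n$.

Next, let $q\in M_n$ be equivalent to an earlier point $p$. If $r_n$ is small, the poles of $(p,q)$ are close to $\pm e^{i\varphi(p)}$. By (c) and compactness, $k(p,\cdot)$ then vanishes on a neighbourhood of the poles of uniform size, and
\begin{equation}\label{eq:unperturbed}
v\longmapsto\langle z(q)-z(p),v\rangle-k(p,v)
\end{equation}
has no critical points other than the poles. Fix $r_n$ with these properties, small enough for (a) to hold on $M_n$ with $k=0$.

\medskip\noindent\emph{Choice of $k$.}
For $q\in M_n$, consider the points $\pm e^{i\varphi(q)}$ together with the poles of $(p,q)$, where $p\in M_0\sqcup\dots\sqcup M_n$ runs through the other points equivalent to $q$. These points of $S^m$ are pairwise distinct. Choose $\eta>0$, independent of $q$, such that the closed caps of radius $\eta$ around them are disjoint. If $p$ is an earlier point, we also ask that $k(p,\cdot)$ vanish on the two caps of $(p,q)$.

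Let $\mathcal T$ consist of all overlaps from $M_n$ to earlier members, and of one overlap from each pair $\{t,t^{-1}\}$ of overlaps from $M_n$ to itself. Note that $t\neq t^{-1}$, since their phase differences are opposite and non-zero. For $t\in\mathcal T$ and $q\in R_t$, let $b_t(q,v)$ be a fixed bump function of the distance from $v$ to the poles of $(t(q),q)$. We take it equal to $1$ up to distance $\eta/2$, and to $0$ from distance $\eta$ on. On $M_n\times S^m$, define
\[ k(q,v)=\sum_{t\in\mathcal T}g_t(q)\,b_t(q,v)\,,\]
where the $g_t$ are provided by Lemma~\ref{lem:small} and are extended by zero. If they are sufficiently $C^1$-small, then (a) and (c) hold on $M_n$.

\medskip\noindent\emph{Verification of (b).}
It is enough to treat $t\in\mathcal T$. Let $q\in R_t$, and put $p=t(q)$ and $D(q)=z(q)-z(p)$.

Suppose that $v$ has distance at least $\eta/2$ from the poles of $(p,q)$. Before the terms $g_tb_t$ are added, the $v$-derivative of the function in (b) is that of \eqref{eq:unperturbed}, with $k=0$ if $p\in M_n$. It has a positive lower bound that does not depend on $q$ or on the $g_t$. It therefore remains non-zero if the $g_t$ are small.

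If $v$ is closer to the poles, then all terms of $k(q,v)$ and $k(p,v)$ vanish, except for $g_t(q)b_t(q,v)=g_t(q)$. The function in (b) then equals
\[ (F_t+g_t)(q)+\langle D(q),v\rangle\,.\]
At a critical point we must have $v=\pm D/|D|$. There the $q$-derivative is $d(F_t+g_t)\pm d|D|$. The norm $|D|$ is constant, since the phase difference is constant. As $F_t+g_t$ is regular, there is no critical point.
\end{proof}

\section{Overlap systems from triangulated surfaces}

The aim of this section is to construct removable overlap systems of dimension three. We define the manifolds and their overlaps in Section~\ref{subsec:triangles}. The function $f$ is glued from local models in Section~\ref{subsec:local}, and removability is proved in Section~\ref{subsec:removable}.

\subsection{Rescaled triangulations}\label{subsec:triangles}

\begin{definition}
A \emph{coloured surface} is a closed, connected, oriented surface $Q$ that is glued from finitely many triangles with vertices coloured $1,2,3$, by colour-preserving affine identifications of their sides. An edge has colour $i$ if it is opposite to a vertex of colour $i$.

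A \emph{matching} is a set of disjoint pairs of cells. Each pair consists of a triangle and one of its edges, or of an edge and one of its endpoints. We require that all triangles, all edges and at least one vertex be matched.
\end{definition}

A matching is thus a combinatorial vector field \cite{For98} whose only rest points are vertices. We fix a coloured surface $Q$ with a matching.

Let $N\in\{\frac{21}2,\frac{23}2,\dots\}$. We write $Q_N$ for the surface $Q$ with barycentric coordinates $x_1,x_2,x_3\geq0$, scaled so that $x_1+x_2+x_3=N$. A point is determined by its open cell and its coordinates. Since $N$ is a half-integer, at most two coordinates can be close to integers at the same point.

Fix $b\in(\frac9{10},1)$, to be specified in Construction~\ref{constr:f}. Let $p\in Q_N$ and $q\in Q_{N'}$. We declare $p\sim q$ if they lie in the same open cell of $Q$, the vector $u=x(q)-x(p)$ lies in $\Z^3$, and
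\begin{equation}\label{eq:relation}
u_i=0\quad\text{or}\quad\min\big(x_i(p),x_i(q)\big)>b\qquad\text{for each }i\,.
\end{equation}
This is an equivalence relation.

\begin{lemma}\label{lem:regions}
Let $u\neq0$, and put $J=\{i:u_i=0\}$ and $y_i=\min(x_i,x_i+u_i)$. The set of points $p\in Q_N$ that satisfy \eqref{eq:relation} is open. If it is non-empty, its components are discs $P$. They correspond to the triangles of $Q$ if $J=\emptyset$, to the edges of colour $i$ if $J=\{i\}$, and to the vertices of the remaining colour if $|J|=2$. In each triangle containing that cell, $P$ is given by
\[ y_i>b\qquad\text{for all }i\notin J\,.\]
Moreover, $y_1+y_2+y_3$ is a constant half-integer that is at least $\frac72-|J|$.
\end{lemma}

\begin{proof}
In each triangle of $Q_N$, the inequalities cut out a smaller triangle. It meets exactly those edges whose colour lies in $J$. This gives the description of the components. The sum of the $y_i$ is a half-integer greater than $(3-|J|)b$, which gives the last claim.
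\end{proof}

\begin{construction}\label{constr:M}
We first choose a smooth structure on $Q_N$. On the open triangles we use the affine one. Let $\nu$ be a smooth $1$-periodic function that equals $0$ within $\frac1{10}$ of $\Z$, and $1$ within $\frac1{10}$ of $\frac12+\Z$. Near an open edge of colour $i$, with remaining colours $j<k$, we use the coordinates
\[ \big(\pm x_i,\ x_j+\nu(x_j)x_i\big)\,,\]
where the sign distinguishes the two sides. The second coordinate equals $x_j$ where $x_j$ is near an integer, and $N-x_k$ where $x_k$ is near an integer. So every barycentric coordinate is smooth wherever it lies within $\frac1{20}$ of a positive integer. Finally, we extend the smooth structure over each vertex $v$, and choose a small closed disc $D_v$ around $v$. We make these choices in the same way for all $N$.

Given integers $e_v$, let $M_N\to Q_N$ be the circle bundle obtained from $Q_N\times S^1$ by regluing each $D_v\times S^1$ with a clutching function of degree $e_v$. We write $w\in S^1\subset\C$ for the fibre coordinate. We lift $\sim$ to $\coprod_NM_N$ by requiring that $w$ be preserved. The overlaps are the translations by vectors $u\neq0$, restricted to the solid tori $R$ over the discs $P$ of Lemma~\ref{lem:regions}. The manifold $M_{21/2}$ plays the role of $M_0$.
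\end{construction}

\begin{remark}\label{rem:invariant}
If $p\sim q$ and $x_i(p)<\frac12$, then $u_i=0$. Invariant objects can therefore be constructed in three steps. One starts with objects on the triangles that are periodic under $\Z^3$. One then modifies them near the edges, periodically along each edge. Finally one modifies them near the vertices, independently of $N$. We use this three times.
\begin{enumerate}[(1)]
\item Every germ of a function extends to an invariant function. Indeed, extend it periodically over its triangle or along its edge, and cut it off near the boundary of that cell. Near a vertex, a cut-off suffices. This gives (O4).
\item There is an invariant metric with the following properties. It is a product with the metric of $S^1$ away from the vertices. At every point, the covectors $dx_i$ for which $x_i$ lies within $\frac1{20}$ of a positive integer are orthonormal. Indeed, this concerns at most two indices at a time, and it is preserved under convex combinations of dual metrics.
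\item There is a phase. Choose $a\in\R^3$ with $a_1,a_2,a_3,\pi$ linearly independent over $\mathbb Q$. Under an overlap, $\langle a,x\rangle$ changes by the constant $\langle a,u\rangle\notin\pi\Z$. Near an edge, $\langle a,x\rangle$ is the sum of an affine function of the second edge coordinate and a periodic function. We cut off the periodic summand near the edge, and then smooth the result near the vertices. Both corrections are invariant.
\end{enumerate}
\end{remark}

Fix such a metric, and let $\delta>0$ be small. Let $\varrho$ be a bump function supported in $[-2,2]$ that equals $1$ on $[-1,1]$. Put
\[ h=\sum_{i=1}^3\ \sum_{l\geq1}\tfrac14(x_i-l)^4\,\varrho\Big(\frac{x_i-l}\delta\Big)\,,\]
where $l$ runs through the positive integers. The function $h$ is smooth and invariant, and its $C^2$-norm is $O(\delta^2)$. So (O1) holds for small $\delta$. Where $|x_i-l|\leq\delta$, the gradient $\xi$ satisfies $\xi x_i=(x_i-l)^3$. There we define the flat coordinate
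\[ \kappa(x_i)=\operatorname{sign}(l-x_i)\,\exp\Big(-\frac1{2(x_i-l)^2}\Big)\,,\qquad\text{so that}\qquad\xi\,\kappa(x_i)=\kappa(x_i)\,.\]

\subsection{Local models}\label{subsec:local}

We identify a pair $(\Phi,\chi)\in\C\times\R$ with the function $w\mapsto\chi+\Re(\overline\Phi w)$ on $S^1$, and we put $\mathbf e=(1,0)$. If $\Phi\neq0$, we call $\mu=\chi/|\Phi|$ the \emph{slope} of the pair.

\begin{definition}
Consider a smooth path in $(\C\setminus0)\times\R$. It is \emph{plain} if its slope satisfies $|\mu|<1$. It is an \emph{exit} if $|\mu|<1$ near its ends and $\mu$ takes each of the values $1$ and $-1$ exactly twice, with non-zero derivative.
\end{definition}

Both notions are unchanged if the path is reversed, negated or multiplied by a positive function. We fix a compactly supported function $\mu_0$ on an open interval, with $|\mu_0|\leq2$, such that $(1,\mu_0)$ is an exit.

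The following model describes four sheets near a point where two branch lines cross.

\begin{definition}
A \emph{corner model} consists of three maps $\R^2\to\C\times\R$ of the form
\[ A=s_+\mathbf e+A'\,,\qquad B=t_+\mathbf e+B'\,,\qquad C=(s_++t_+)\mathbf e+C'\,,\]
where $(s,t)$ are the coordinates of $\R^2$. The maps $A',B',C'$ are positively homogeneous of degree one and smooth away from the origin. They are supported in a sector $\{0\leq t/K\leq s\leq Kt\}$. Along the segment $\{s+t=1,\ s,t>0\}$, we require that:
\begin{enumerate}[(1)]
\item The paths $A$, $B$, $C-A$ and $C-B$ are plain. The $\C$-components of $A$ and $B$ have positive real part.
\item The paths $C$ and $A-B$ are either both plain or both exits.
\end{enumerate}
According to the alternative in (2), we speak of a \emph{plain corner} or an \emph{exit corner}.
\end{definition}

\begin{lemma}
Plain corners and exit corners exist.
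\end{lemma}

\begin{proof}
It suffices to define the maps on the segment. Consider the space of triples of distinct non-zero complex numbers whose first two entries have positive real part. This space is connected. Choose a smooth path $(A,B,C)$ in it that equals $(s,t,s+t)$ near both ends of the segment. With all $\R$-components equal to zero, this is a plain corner.

For an exit corner, let the path rest at $(1,\frac{11}{10},2)$ on one subinterval, and at $(1,2,\frac1{10})$ on another. On the first subinterval, give $A$ the $\R$-component $\mu_0/10$. On the second, do the same for $C$. Then $A-B$ and $C$ become exits, while the slopes of the paths in (1) are at most $\frac29$ in absolute value.
\end{proof}

\begin{construction}\label{constr:f}
Let $\beta$ be a smooth function, supported in $[1-2\delta,1]$, that equals $\kappa$ on $[1-\delta,1]$. We define $f$ on $M_N$ as the sum of the following terms.
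\begin{enumerate}[(1)]
\item \emph{Wall terms.} These are the functions $\beta(x_i)\,\mathbf e$ for $i=1,2,3$.
\item \emph{Corner terms.} Consider a triangle and two colours $i<j$, and let $k$ be the remaining colour. We use a fixed exit corner if the triangle is matched with its edge of colour $k$, and a fixed plain corner otherwise. Put $s=\kappa(x_i)$ and $t=\kappa(x_j)$. We add
\begin{itemize}
\item $C'(s,t)$ near the point $(x_i,x_j)=(1,1)$,
\item $A'(s,t)$ near the points $(1,l)$ with $l\geq2$ an integer, and
\item $B'(s,t)$ near the points $(l,1)$ with $l\geq2$ an integer.
\end{itemize}
Each of these is multiplied by the same cut-off function of $s+t$. It equals $1$ up to $\beta(1-\delta)/2$, and vanishes from $\beta(1-\delta)$ on.
\item \emph{Edge terms.} Suppose that an edge of colour $i$ is matched with its endpoint $v$, of colour $j$. In one of the two adjacent triangles, consider the segment $\{x_j=1,\ \frac1{10}<x_i<\frac15\}$. It lies near the end of the edge that is \emph{far} from $v$. Regard $\mu_0$ as a function on this segment, and extend it constantly along the gradient lines of $x_j$. We add $\beta(x_j)\,(0,\mu_0)$.
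\end{enumerate}
For small $\delta$, the corner and edge terms have pairwise disjoint supports inside the open triangles. The corner terms are smooth at $s=t=0$. Indeed, $s$ and $t$ are comparable on their support, so that each derivative is bounded by $s$ times a negative power of $|x_i-l|$. All terms vanish near the vertices.

Finally, we choose $b\in(1-\delta,1)$ so close to $1$ that $(1+K)\beta(b)<\beta(1-\delta)/2$. Then the cut-off in (2) has no effect at points where $s\leq\beta(b)$ or $t\leq\beta(b)$. None of the earlier choices depended on $b$.
\end{construction}

\begin{lemma}\label{lem:difference}
Consider an overlap with domain $R$ over a disc $P$, and let $F$ be the difference of $f$ and its translate. We use the notation of Lemma~\ref{lem:regions}.
\begin{enumerate}[(1)]
\item The function $F$ vanishes wherever $y_i\geq1$ for all $i\notin J$. It satisfies $\xi F=F$ on $\overline R$, and $\xi$ points strictly outwards along $\partial R$.
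\item Along $\partial P$, the function $F$ is a loop in $(\C\setminus0)\times\R$. If $P$ corresponds to a matched cell, this loop consists of one exit and a plain path. If $P$ corresponds to an unmatched vertex $v$, the loop is plain, and the winding number of its $\C$-component depends only on $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\notin J$, the larger of $x_i$ and $x_i+u_i$ is at least $1+b$. The wall terms therefore contribute $\sum_{i\notin J}\pm\beta(y_i)\mathbf e$ to $F$.

Consider the corner terms for two colours $i<j$. They cancel if $i,j\in J$. By periodicity, they also cancel unless $y_i$ or $y_j$ is close to $1$ for an index outside $J$. In the remaining cases, $F$ is given as follows, up to sign and with the wall terms included.
\begin{itemize}
\item Suppose that $i,j\notin J$ and $(y_i,y_j)$ is near $(1,1)$. This happens at a corner of $P$. Then $F=C$ if $u_i$ and $u_j$ have the same sign, and $F=A-B$ otherwise.
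\item Suppose that $i\notin J$, $j\in J$ and $(y_i,y_j)$ is near $(1,1)$. Then $F=C-B$. With the roles of $i$ and $j$ exchanged, $F=C-A$.
\item Suppose that $i\notin J$ and $(y_i,y_j)$ is near $(1,l)$ with $l\geq2$. Then $F=A$. With the roles exchanged, $F=B$.
\end{itemize}
In each case $s\leq\beta(b)$ or $t\leq\beta(b)$, so the cut-off has no effect. An edge term with colours $i,j$ as in Construction~\ref{constr:f} contributes only if $i\in J$ and $j\notin J$. It then gives $F=\pm\beta(y_j)(1,\mu_0)$.

All these expressions satisfy $\xi F=F$, and they vanish where claimed. On a side $\{y_i=b\}$ of $P$ we have $\xi y_i=(b-1)^3<0$. This proves (1).

The list also shows that the loop in (2) is plain, except where it passes an edge term or a corner of $P$ that carries an exit corner. Each such passage runs through exactly one exit. Here we use the last claim of Lemma~\ref{lem:regions}: if $J=\{i\}$, the sides of $P$ extend from $x_i=0$ to at least $x_i=\frac12$, so they cross the edge terms completely. We now count the exits.
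\begin{itemize}
\item If $P$ corresponds to a triangle, it has three corners, of which exactly one is an exit corner. It meets no edge term.
\item If $P$ corresponds to an edge, it has one corner in each adjacent triangle. This is an exit corner if and only if the triangle is matched with the edge. The boundary meets an edge term if and only if the edge is matched with a vertex, and then it meets exactly one. So there is one exit in total.
\item If $P$ corresponds to a vertex $v$, it has no corners. Its boundary crosses each edge at $v$ near the end far from $v$. So it meets one edge term if $v$ is matched, and none otherwise.
\end{itemize}
In the last case, only the sign of the loop and the number of passages of types $A$ and $B$ depend on the overlap. These passages stay in a half-plane, so they do not affect the winding number.
\end{proof}

We can now fix the integers $e_v$ of Construction~\ref{constr:M}. Let $v$ be unmatched, and let $\Phi$ be the $\C$-component of the loop in Lemma~\ref{lem:difference}. We choose $e_v$ so that the section $w=\Phi/|\Phi|$ over $\partial P$ has degree one in a trivialization of the circle bundle over $P$. For matched vertices, $e_v$ is arbitrary. As at least one vertex is matched, the Euler number of $M_N\to Q_N$ can take any value.

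\subsection{Removability}\label{subsec:removable}

A \emph{longitude} of a solid torus is an embedded circle in its boundary that generates the fundamental group of the solid torus. The next lemma is a version for functions of the fact that two longitudinal sutures make a solid torus a product sutured manifold \cite{Gab83}.

\begin{lemma}\label{lem:solidtorus}
Let $W$ be a solid torus with a collar $(1-\epsilon,1]\times\partial W$, with first coordinate $r$. Let $F_1\colon\partial W\to\R$ have $0$ as a regular value, and suppose that $F_1^{-1}(0)$ consists of two longitudes. Then there is a regular function on $W$ that equals $rF_1$ near $\partial W$.
\end{lemma}

\begin{proof}
We can identify $W$ with $\{|z|\leq1\}\times S^1$ in such a way that $r=|z|$ near the boundary, and $F_1$ has the same zeros and signs as $\Re z$. Then $F_1=e^k\Re z$ for a smooth function $k$ on $\partial W$, which we extend radially. Let $\zeta(|z|)$ be non-decreasing, equal to $0$ near the core and to $1$ near the boundary. For a constant $c<\min k$, put
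\[ G=\exp\big(\zeta k+(1-\zeta)c\big)\,\Re z\,.\]
Where $\Re z\neq0$, the radial derivative of $|G|$ is positive. Where $\Re z=0$, the differential of $G$ is a positive multiple of $d\Re z$.
\end{proof}

\begin{theorem}\label{thm:system}
Let $Q$ be a coloured surface with a matching, and let $Y$ be the total space of an oriented circle bundle over $Q$. There is a removable overlap system with a phase, all of whose members are diffeomorphic to $Y$. Its overlaps preserve orientations.
\end{theorem}

\begin{proof}
We use the data constructed above, with the $e_v$ chosen so that $M_N\cong Y$. We have already established (O1), (O4) and the existence of a phase.

For (O2), let $p\in M_N$ with $N>\frac{21}2$. Some coordinate of $p$ exceeds $3$, and we lower it by $1$. Repeating this step leads to an equivalent point of $M_{21/2}$. For the resulting overlap we have $y_i(p)>2$ for all $i\notin J$. So $F$ vanishes near $p$ by Lemma~\ref{lem:difference}.

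Now consider any overlap. Push $\partial P$ slightly inwards along $\xi$ and round its corners. This gives a smooth curve $\gamma\subset P$ that is transverse to $\xi$, and whose forward flow lines meet $\partial P$ bijectively. Let $W\subset R$ be the solid torus over the disc bounded by $\gamma$. In the collar of $\partial W$ with $\xi=r\partial_r$, we have $F=rF_1$, where
\[ F_1=|\Phi|\,\big(\mu+\cos(\arg w-\arg\Phi)\big)\,.\]
The slope $\mu$ and the argument of $\Phi$ are constant along flow lines, so they are described by Lemma~\ref{lem:difference}. Since $\mu$ crosses $\pm1$ transversely, $0$ is a regular value of $F_1$. Together with $\xi F=F$, this shows that $F$ has no critical points between $\partial W$ and $\partial R$, including on $\partial R$. This completes the proof of (O3).

It remains to show that $F_1^{-1}(0)$ consists of two longitudes. Lemma~\ref{lem:solidtorus} then provides a regular function on $R$ that agrees with $F$ outside $W$.

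Suppose that $P$ corresponds to a matched cell. Then $\{|\mu|\leq1\}$ consists of two arcs of $\gamma$, along each of which $\mu$ passes from $1$ to $-1$. Over such an arc, $F_1$ has two zeros in each interior fibre. They merge at $w=-\Phi/|\Phi|$ over one end, and at $w=\Phi/|\Phi|$ over the other. So they form a circle that is isotopic to a fibre, and the fibres are longitudes.

Suppose that $P$ corresponds to an unmatched vertex. Then $F_1^{-1}(0)$ consists of two sections over $\gamma$, both homotopic to $\Phi/|\Phi|$. They are longitudes by the choice of $e_v$.
\end{proof}

\section{Examples}

We exhibit matchings on the torus and on the sphere, and deduce the theorems of the introduction.

\subsection{Circle bundles over the torus and the sphere}

\begin{example}\label{ex:torus}
Glue the opposite sides of a hexagon to obtain $T^2$, and join the centre to the six corners by spokes $s_1,\dots,s_6$. Give the centre the colour $1$, and the corners the colours $2$ and $3$ alternately. This coloured surface has three vertices, six spokes, three outer edges and six triangles.

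Match the centre with $s_1$. For $1\leq l\leq5$, match the triangle between $s_l$ and $s_{l+1}$ with $s_{l+1}$. Match the last triangle with its outer edge. The two remaining outer edges both join the vertices of colours $2$ and $3$, and we match them with these two vertices.
\end{example}

\begin{example}\label{ex:sphere}
Glue two triangles along their boundaries to obtain $S^2$. Match the two triangles with two different edges, and the third edge with one of its endpoints.
\end{example}

\begin{theorem}\label{thm:main}
Let $Y$ be the total space of an oriented circle bundle over $S^2$ or $T^2$. There is a six-dimensional Weinstein domain $X$ with $c_1(X)=0$ that has the following property. For every $m\geq1$, the product $X\times D^*S^m$ contains infinitely many pairwise disjoint embedded exact Lagrangians diffeomorphic to $Y\times S^m$, all of Maslov class zero.
\end{theorem}

\begin{proof}
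Apply Theorem~\ref{thm:system} to Example~\ref{ex:torus} or Example~\ref{ex:sphere}, and then use Proposition~\ref{prop:thick} and Theorem~\ref{thm:separation}. The cotangent fibres form an oriented Lagrangian distribution, which trivializes the canonical bundle. The Lagrangians are transverse to this distribution, so their Maslov classes vanish.
\end{proof}

\subsection{Tori and simply connected Lagrangians}

\begin{corollary}\label{cor:tori}
Let $L=T^n$ or $L=S^3\times S^{n-3}$, where $n\geq4$. There is a Weinstein domain of dimension $2n$ with $c_1=0$ that contains infinitely many pairwise disjoint embedded exact Lagrangians diffeomorphic to $L$, all of Maslov class zero.
\end{corollary}

\begin{proof}
For $T^n$, take $Y=T^3$ and $m=1$ in Theorem~\ref{thm:main}, and multiply by the zero section of $T^*T^{n-4}$. For $S^3\times S^{n-3}$, take the Hopf bundle and $m=n-3$. In both cases, the Lagrangians lie in a compact subset of a product of completed Weinstein domains. Such a product is a Weinstein manifold of finite type, and a large sublevel set contains the compact subset.
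\end{proof}

\begin{remark}\label{rem:dilation}
For $m\geq3$, the manifold $T^*S^m$ admits a dilation over every field, and so does its product with any Liouville manifold, see \cite[Section~2]{Sei14}. For every odd $n\geq7$, we thus obtain a Weinstein manifold with $c_1=0$ and a dilation that contains infinitely many disjoint simply connected Spin Lagrangians. In characteristic two, \cite[Thm.~1.5]{Sei14} bounds the number of disjoint Lagrangians in such a manifold that have $H^1=0$ and Kervaire semi-characteristic $1$. The semi-characteristic of $S^3\times S^{n-3}$ is $0$. So the hypothesis on the semi-characteristic cannot be omitted.
\end{remark}

\begin{thebibliography}{KSW26}

\bibitem[AP98]{AP98}
J.~E. Anderson and I.~F. Putnam.
Topological invariants for substitution tilings and their associated $C^*$-algebras.
\emph{Ergodic Theory Dynam. Systems} 18 (1998), 509--537.

\bibitem[BCC26]{BCC26}
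J.~Brendel, J.-P. Chass\'e and L.~C\^ot\'e.
A note on the cardinality of Lagrangian packings.
arXiv:2604.20628.

\bibitem[CE12]{CE12}
K.~Cieliebak and Y.~Eliashberg.
\emph{From Stein to Weinstein and back}.
AMS Colloquium Publications 59, 2012.

\bibitem[EGL20]{EGL20}
Y.~Eliashberg, S.~Ganatra and O.~Lazarev.
Flexible Lagrangians.
\emph{Int. Math. Res. Not.} (2020), 2408--2435.

\bibitem[EP09]{EP09}
M.~Entov and L.~Polterovich.
Rigid subsets of symplectic manifolds.
\emph{Compos. Math.} 145 (2009), 773--826.

\bibitem[For98]{For98}
R.~Forman.
Combinatorial vector fields and dynamical systems.
\emph{Math. Z.} 228 (1998), 629--681.

\bibitem[Gab83]{Gab83}
D.~Gabai.
Foliations and the topology of $3$-manifolds.
\emph{J. Differential Geom.} 18 (1983), 445--503.

\bibitem[KSW26]{KSW26}
A.~Keating, I.~Smith and M.~Wemyss.
Splitting symplectic monodromy.
arXiv:2601.20438.

\bibitem[Li19]{Li19}
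Y.~Li.
Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres.
arXiv:1907.09257.

\bibitem[OAI26]{OAI26}
OpenAI.
A counterexample to the nearby Lagrangian conjecture.
Preprint, github.com/openai/math, September 2026.

\bibitem[Sei14]{Sei14}
P.~Seidel.
Disjoinable Lagrangian spheres and dilations.
\emph{Invent. Math.} 197 (2014), 299--359. arXiv:1307.4819.

\bibitem[SS12]{SS12}
P.~Seidel and J.~P. Solomon.
Symplectic cohomology and $q$-intersection numbers.
\emph{Geom. Funct. Anal.} 22 (2012), 443--477.

\end{thebibliography}

\end{document}
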